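\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{mtheorem}{Main Theorem}
\newtheorem*{mmtheorem}{Main Theorem (full statement)}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Eu}{\mathcal{E}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}
\title[A stable $h$-principle for regular Poisson structures]{A Stable $h$-Principle for Regular Poisson Structures on Closed Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

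\begin{abstract}
We prove that regular Poisson structures of rank $2k\geq 4$ on a closed manifold satisfy the $h$-principle, with any number of parameters, after one multiplication by the torus of dimension $4k-2$. The torus does not depend on the manifold, and no integrability assumption is made.
\end{abstract}
\maketitle

\section*{Introduction}

A bivector $\pi$ on a manifold $M$ is \textbf{regular of rank $2k$} if
\[E=\pi^\sharp(T^*M)\subset TM\]
has dimension $2k$ at every point. Then $E$ is a symplectic vector bundle, with form $\omega$ inverse to $\pi$. The bivector is \textbf{Poisson} if $[\pi,\pi]=0$. In the regular case this says that $E$ is tangent to a foliation and that $\omega$ is closed on the leaves. So a regular Poisson structure is a foliation by \textbf{symplectic leaves}.

The normal form theorem of Crainic and M\u{a}rcu\c{t} \cite{CM} describes a Poisson structure near a compact leaf, under conditions on its first jet along the leaf. This paper is about the corresponding global questions. Which regular Poisson structures exist on a closed manifold, and when can one be deformed into another? Forgetting the equation $[\pi,\pi]=0$ gives necessary conditions of a topological nature. One says that the \textbf{$h$-principle} holds if they are sufficient. We show that they become sufficient after one stabilization. Below, a bivector on $M$ is also regarded as a bivector on $M\times T$, with no component along $T$.

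\begin{mtheorem}
Let $k\geq2$, let $T$ be the torus of dimension $4k-2$, and let $M$ be any closed manifold.
\begin{enumerate}
\item[(a)] Every regular bivector of rank $2k$ on $M$ is homotopic, through regular bivectors on $M\times T$, to a Poisson structure.
\item[(b)] Let $\pi_p$, $p\in D^d$, be a smooth family of regular bivectors of rank $2k$ on $M$ which are Poisson for $p\in\partial D^d$. On $M\times T$ this family is homotopic, through regular bivectors and relative to $\partial D^d$, to a smooth family of Poisson structures.
\end{enumerate}
\end{mtheorem}

Section \ref{sec-full} contains the full statement, which is relative and covers all principal torus bundles. The proof goes as follows. Outside a subcomplex $\Sigma$ of codimension $2k$, the bundle $E$ embeds in the Lie algebra of $T$, and there we can place the leaves inside the tori. Near $\Sigma$ the Poisson equation can be solved directly (Proposition \ref{prop-skeleton}). Each leaf meets $\Sigma$ in isolated points, which we enclose in a nested system of Darboux balls (Lemma \ref{lem-necks}). Stretching the boundaries of these balls to infinite length makes the two solutions fit together smoothly (Proposition \ref{prop-rescale}).

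Three comments on the statement are in order.\smallskip

1. \emph{The presence of the torus.} Without it the theorem is false. The sphere $S^6$ has a nondegenerate bivector and no symplectic form. The contact distribution of $\C P^5$ is the image of a regular bivector and is not homotopic to a foliation \cite{Bott}. The result does fall short of one natural goal: we do not decide whether the torus can be dropped when the corank is positive and $E$ is homotopic to a foliation.\smallskip

2. \emph{The size of the torus.} If the torus may grow with $\dim M$, then (a) is immediate, since all of $E$ then embeds in its Lie algebra. The content of the theorem is that one torus works for all $M$ and all $d$. For instance, $T^6$ suffices in rank four. In this range characteristic classes force some leaves to leave the tori (Example \ref{ex-cp}).\smallskip

3. \emph{Prescribing a local model.} The deformation can be kept stationary near a compact leaf with finite holonomy (Corollary \ref{cor-leaf}). This covers the regular leaves to which the theorem of \cite{CM} applies.

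\section{Background and first models}

We begin with the known existence results. Then we describe the elementary Poisson structures from which ours are assembled, and state the two external theorems used in the proof.

\subsection{Rank two}
On surfaces every 2-form is closed, so in rank two the problem is one about foliations. Thurston \cite{Th} proved that every 2-plane field on a manifold of dimension at least four is homotopic to a foliation. Hence regular bivectors of rank two on such manifolds are homotopic to Poisson structures.

\subsection{Open manifolds}
Fernandes and Frejlich \cite{FF} proved that, on an open manifold, a regular bivector is homotopic to a Poisson structure if and only if $E$ is homotopic to a foliation. Bertelson \cite{Be1,Be2} studied the problem with the foliation held fixed, and found both obstructions and an $h$-principle.

\subsection{Closed manifolds}
In rank at least four, the constructions in the literature that we know of concern particular manifolds or special families. Among them are Mitsumatsu's structure on $S^5$ \cite{Mi}, Mori's on $S^4\times S^1$ \cite{Mo}, and those of Osorno Torres \cite{Os}. Broader existence results are available when the leaves are only required to be conformally symplectic \cite{GT}.

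\subsection{Invariant bivectors}
Let $T=\R^r/\mathbb{Z}^r$ and let $P\to X$ be a principal $T$-bundle. Invariant bivectors on $P$ are sections of $\Lambda^2(TP/T)$, and there is an exact sequence of bundles over $X$,
\[0\longrightarrow \R^r\longrightarrow TP/T\longrightarrow TX\longrightarrow0.\]
A connection is a splitting $h:TX\to TP/T$. If $\pi$ is a regular bivector on $X$ with image $E$, and $\phi$ is a bundle map defined on $E$, we write $\phi_*\pi=\Lambda^2\phi(\pi)$. This has rank $2k$ wherever $\phi$ is injective.

An invariant regular bivector is \textbf{horizontal} if its image meets $\R^r$ only in zero. Equivalently, it has the form $h_*\pi$. We use two facts.
\begin{itemize}
\item[(V)] Every section of $\Lambda^2\R^r$ over $X$ is a Poisson structure on $P$. Indeed, it is tangent to the fibres and constant on each of them.
\item[(H)] The bivector $h_*\pi$ is Poisson if and only if $\pi$ is Poisson and the curvature of $h$ vanishes on its leaves. Indeed, the leaves of $h_*\pi$ are then the horizontal lifts of those of $\pi$.
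\end{itemize}
Note that $h$ and $h+dF$ have the same curvature, for any $F:X\to\R^r$.

\subsection{A dilation path}\label{ss-dilation}
Suppose that $h_*\pi$ is Poisson and that $f:X\to\R^r$ is an immersion on each leaf. Consider
\[\Pi_s=(s\,h+df)_*\pi,\qquad s\in[0,1].\]
For $s>0$ this equals $(h+d(f/s))_*(s^2\pi)$, which is Poisson by (H). For $s=0$ it is of type (V). So, as the symplectic form is scaled up to infinity, the leaves turn into the tori and the rank stays constant. This path plays a role similar to that of the dilation path in \cite{CM}, which joins a Poisson structure to its local model. Our task will be to let $s$ vary along the leaves.

Several ingredients have precedents. Exchanging the degenerate directions of a Lie algebroid for directions in an extra factor is the regularisation of del Pino and Witte \cite{dPW}; for log-symplectic structures see \cite{Os}. The conical ends that we create resemble those of Lanius's scattering-symplectic manifolds \cite{La}. Lengthening the collar of a contact hypersurface is the neck stretching of \cite{EGH}. The induction over a skeleton in Section \ref{sec-step1} follows the pattern of \cite{Th}.

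\subsection{Two tools}
The first is a consequence of Thurston's jiggling lemma \cite{Th}.

\begin{theorem}\label{thm-jiggle}
Let $E$ be a distribution of codimension $q$ on a closed manifold. There is a smooth triangulation in which every closed simplex $\sigma$ of dimension at most $q$ satisfies $T_z\sigma\cap E_z=0$ for all $z\in\sigma$.
\end{theorem}

The second is Gromov's convex integration theorem \cite{Gr}, \cite[Theorem 18.4.1]{EM}. Let $\mathcal{R}\subset J^1(Y,\R^r)$ be open. The jets at a point with a given value and a given restriction to a hyperplane form an affine space of dimension $r$. One calls $\mathcal{R}$ \textbf{ample} if, for each such space, every component of its intersection with $\mathcal{R}$ has the whole space as convex hull. This holds if each intersection is empty, or is everything, or is the complement of an affine subspace of codimension at least two.

\begin{theorem}\label{thm-gromov}
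Let $\mathcal{R}$ be open and ample. A section of $\mathcal{R}$ which is holonomic near a closed set $C$ is homotopic to a holonomic one, through sections of $\mathcal{R}$ and relative to a neighbourhood of $C$.
\end{theorem}

\section{The full statement: consequences and examples}\label{sec-full}

We now state the theorem in the form in which it is proved, and derive the version of the introduction. Parameters are encoded by a foliation $\HH$ of $X$. An invariant bivector on $P$ is \textbf{tangent to $\HH$} if its image projects into $T\HH$.

\begin{mmtheorem}
Let $k\geq2$ and $r\geq4k-2$. Let $P\to X$ be a principal $T^r$-bundle over a closed manifold, and let $\HH$ be a foliation of $X$. Let $\Pi_0=h_*\pi$ be a horizontal bivector of rank $2k$ tangent to $\HH$. Let $\mu:X\to[0,1]$ be a smooth function such that
\[\pi^\sharp(d\mu)=0\quad\text{and}\quad\Pi_0\text{ is Poisson over a neighbourhood of }\supp\mu.\]
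Then there is a smooth path $\Pi_t$, $t\in[0,1]$, of invariant bivectors of rank $2k$ tangent to $\HH$, such that $\Pi_t=\Pi_0$ over $\mu^{-1}(1)$ and $\Pi_1$ is Poisson.
\end{mmtheorem}

\begin{proof}[Deduction of the version in the introduction]
For (a), take $X=M$, $P=M\times T$, $\mu=0$ and $T\HH=TM$.

For (b), we may assume that the family is constant along the rays in a collar of $\partial D^d$. Doubling gives a smooth family over $S^d$ which is Poisson near the equator. View it as a bivector on $X=M\times S^d$, tangent to the foliation $\HH$ by copies of $M$. Let $\mu$ be a function on $S^d$ which equals $1$ on the equator and is supported near it. Apply the full statement to $X\times T$ and restrict to one hemisphere.
\end{proof}

\begin{corollary}\label{cor-unique}
If two regular Poisson structures of rank $2k\geq4$ on a closed manifold $M$ are homotopic as regular bivectors, then they are joined by a path of regular Poisson structures on $M\times T^{4k-2}$.
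\end{corollary}

This is the case $d=1$ of (b). With a somewhat larger torus, horizontality is not needed for existence.

\begin{corollary}\label{cor-bundles}
Let $P\to X$ be a principal $T^r$-bundle over a closed manifold, with $k\geq 2$ and $r\geq6k-2$.
\begin{enumerate}
\item[(1)] Every invariant regular bivector of rank $2k$ on $P$ is homotopic to a Poisson structure.
\item[(2)] For every symplectic vector bundle $E$ of rank $2k$ over $X$, the pull-back of $E$ is isomorphic to the bundle tangent to the leaves of a regular Poisson structure on $P$.
\end{enumerate}
\end{corollary}

\begin{proof}
Write $T^r=T'\times T''$ with $\dim T'=4k-2$. A connection gives $TP/T^r=TX\oplus\mathfrak{t}''\oplus\mathfrak{t}'$. The space of injections $\R^{2k}\to\R^m$ is $(m-2k-1)$-connected. Since $\dim T''\geq2k$, the bundle $E$ embeds in $TX\oplus\mathfrak{t}''$, and any two embeddings of $E$ in $TP/T^r$ are homotopic. An embedding in $TX\oplus\mathfrak{t}''$ defines a bivector which is horizontal for $P\to P/T'$. Apply the theorem to this bundle.
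\end{proof}

\begin{corollary}\label{cor-leaf}
In part (a) of the theorem, suppose that the bivector is already Poisson near a compact leaf $S$ with finite holonomy. Then the homotopy can be chosen stationary near $S\times T$.
\end{corollary}

\begin{proof}
By local Reeb stability, the foliation near $S$ is the suspension of an orthogonal representation of a finite group. A bump function of the distance to $S$ in this model is constant on the leaves, and serves as $\mu$.
\end{proof}

\begin{example}\label{ex-cp}
Let $E=\mathcal{O}(1)^{\oplus k}$ over $\C P^N$. By Corollary \ref{cor-bundles}, it is the leaf bundle of a regular Poisson structure on $\C P^N\times T^{6k-2}$, for every $N$. For large $N$ no structure of type (V) has this leaf bundle. A complement of $E$ in $\R^{6k-2}$ would have rank $4k-2$ and total Pontryagin class $(1+x^2)^{-k}$, where $x$ generates $H^2(\C P^N)$. This class has a nonzero term in every degree $4j\leq 2N$.
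\end{example}

\begin{example}
Two symplectic forms on a closed manifold $M^{2k}$, $k\geq2$, whose almost complex structures are homotopic, are joined by a path of Poisson structures of rank $2k$ on $M\times T^{4k-2}$. So Gromov--Witten invariants give no obstruction to such paths.
\end{example}

\begin{example}
The extra factor can be taken simply connected. The map $M\times(S^3)^{r}\to M\times(S^2)^{r}$ is a principal $T^r$-bundle, for which bivectors on $M$ are horizontal. Hence (a) and (b) hold with $(S^3)^{4k-2}$ in place of $T$.
\end{example}

\section{Rescaling along the leaves}\label{sec-rescale}

In this section we extend the formula of subsection \ref{ss-dilation} to functions $s$ which are not constant on the leaves. We fix a horizontal bivector $h_*\pi$ of rank $2k$ on $P$, with $X$ closed, and an open set $N\subset X$ over which it is Poisson. We write $\F$ for the symplectic foliation of $N$ and $d_\F$ for the differential along its leaves.

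\begin{definition}
A \textbf{box} is a subset $D_\epsilon\times V$ of a chart of $N$ in which $\pi$ is the standard constant bivector of $\R^{2k}$. Here $D_\epsilon\subset\R^{2k}$ is the closed ball of radius $\epsilon$, with coordinate $x$, and $V$ is a compact domain in a transversal, with coordinate $y$. The \textbf{neck} of the box is
\[\{\epsilon/2\leq|x|\leq\epsilon\}\times V.\]
On the neck, $\Eu=\sum x_i\partial_{x_i}$ is the Euler vector field, and $Q:E\to E$ is the Euclidean orthogonal projection onto $\R\Eu$.
\end{definition}

Fix finitely many boxes whose necks are pairwise disjoint. The boxes themselves may overlap.

\begin{definition}\label{def-scale}
A \textbf{scale} is a smooth function $u:X\to[0,\infty)$, with support in $N$, such that:
\begin{itemize}
\item the support of $d_\F u$ lies in the union of the interiors of the necks;
\item on each neck, $u$ is a function of $(|x|,y)$ and $\Eu(u)\leq0$.
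\end{itemize}
A \textbf{conical framing} for $u$ is a pair consisting of a smooth bundle map $\alpha:E\to\R^r$ over $X$ and a smooth map $f:N\to\R^r$, such that:
\begin{enumerate}
\item[(i)] $\alpha$ is injective at the points where $u=0$;
\item[(ii)] $\alpha=d_\F f$ at the points where $u>0$;
\item[(iii)] $\Eu(f)=f$ on each neck.
\end{enumerate}
\end{definition}

Given a scale $u$, we define $A:E\to E$. Put $A=0$ where $u=0$. Where $u>0$, put $s=e^{1-1/u}$ and
\begin{equation}\label{eq-A}
A=\begin{cases}
s\,\id&\text{outside the necks},\\[2pt]
s\Bigl(\id-\dfrac{v}{u^2+v}\,Q\Bigr)&\text{on a neck, with }v=-\Eu(u)\geq0.
\end{cases}
\end{equation}

\begin{proposition}\label{prop-rescale}
The map $A$ is smooth. For every conical framing $(\alpha,f)$, the bivectors
\[\Pi_t=\bigl(h\circ((1-t)\,\id+tA)+t\alpha\bigr)_*\pi,\qquad t\in[0,1],\]
have rank $2k$, and $\Pi_1$ is Poisson.
\end{proposition}

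\begin{proof}
\emph{Smoothness.} The function $v$ has compact support in the interior of the neck, so $A$ is smooth on $\{u>0\}$. Since $u^2+v\geq u^2$, each derivative of $A$ on this set is bounded by $Cu^{-m}e^{-1/u}$, for some $C$ and $m$. Hence the extension by zero is smooth.

\emph{Rank.} Where $u>0$, the eigenvalues of $A$ are $s$ and possibly $su^2/(u^2+v)$, and both are positive. So $(1-t)\id+tA$ is invertible, except when $t=1$ and $u=0$. In that case $\alpha$ is injective by (i).

\emph{The Poisson equation.} We first work on $\{u>0\}\subset N$. Consider the leafwise 2-form $\omega_A=\omega(A^{-1}\cdot,A^{-1}\cdot)$, whose inverse is $A_*\pi$, and the map $F=f/s$. We claim that
\begin{equation}\label{eq-two}
d_\F\omega_A=0,\qquad d_\F F\circ A=\alpha.
\end{equation}
Outside the support of $d_\F u$, the function $s$ is locally constant on the leaves. There $\omega_A=\omega/s^2$ and $d_\F F=\alpha/s$, so both identities hold.

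In the interior of a neck, consider the $\R^{2k}$-valued map $\varphi(x,y)=x/s(x,y)$. Since $u$ is radial,
\[d_\F\log s=\frac{d_\F u}{u^2}=-\frac{v}{u^2}\,\frac{\langle x,\cdot\rangle}{|x|^2}.\]
Therefore
\[d_\F\varphi=\frac1s\bigl(\id-x\otimes d_\F\log s\bigr)=\frac1s\Bigl(\id+\frac{v}{u^2}Q\Bigr)=A^{-1}.\]
So $\omega_A$ is the leafwise pull-back by $\varphi$ of the standard symplectic form, and is closed. By (iii) we have $f=d_\F f(\Eu)$, and hence
\[d_\F F=\frac1s\bigl(d_\F f-f\,d_\F\log s\bigr)=d_\F f\circ d_\F\varphi=\alpha\circ A^{-1}.\]
This proves \eqref{eq-two}.

By \eqref{eq-two}, over $\{u>0\}$ we have
\[\Pi_1=(h+dF)_*(A_*\pi).\]
Here $A_*\pi$ is Poisson, with foliation $\F$, and $h+dF$ is flat along $\F$. By (H), $\Pi_1$ is Poisson there. Over the interior of $\{u=0\}$ we have $\Pi_1=\alpha_*\pi$, which is Poisson by (V). The union of these two open sets is dense, so $[\Pi_1,\Pi_1]=0$ everywhere.
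\end{proof}

\section{Proof of the main theorem, first step: near a skeleton}\label{sec-step1}

From now on we are in the setting of the full statement. In this section we solve the Poisson equation near a subcomplex of codimension $2k$.

We use Darboux's theorem with parameters, in the following form. Let $\pi$ be a regular Poisson structure, let $\tau$ be a transversal to its leaves, and let $e_y:\R^{2k}\to E_y$, $y\in\tau$, be a smooth symplectic frame. Then there is a chart $\Psi(x,y)$, defined near $\{0\}\times\tau$, in which $\pi$ is standard, and such that
\begin{equation}\label{eq-jet}
\Psi(0,y)=y,\qquad d_x\Psi(0,y)=e_y.
\end{equation}
It is obtained from the leafwise exponential map by Moser's argument, using radial primitives.

\begin{lemma}\label{lem-simplex}
Suppose that $h_*\pi$ is Poisson over a neighbourhood of a closed set $K$. Let $\sigma$ be a smoothly embedded closed simplex with $T\sigma\cap E=0$. Then there is a homotopy $(\pi_t,h_t)$ of $(\pi,h)$, stationary near $K$, such that $(h_1)_*\pi_1$ is Poisson over a neighbourhood of $K\cup\sigma$. The $\pi_t$ are regular, tangent to $\HH$, and as $C^0$-close to $\pi$ as we wish.
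\end{lemma}

\begin{proof}
Thicken $\sigma$ to a submanifold $\tau$ complementary to $E$, over which $E$ has a symplectic frame $e$. Let $O$ be a neighbourhood of $K$ on which $\pi$ is Poisson, and let $\Psi_0$ be a Darboux chart along $\tau\cap O$ satisfying \eqref{eq-jet}. Each $\Psi_0(\cdot,y)$ takes values in a leaf of $\HH$. So we can write $\Psi_0(x,y)=\exp_y\psi(x,y)$, where $\exp$ is the exponential map of the leaves of $\HH$ for some metric.

Choose a function $\beta$ with compact support in $\tau\cap O$, equal to $1$ near $K\cap\sigma$. Put
\[\Psi(x,y)=\exp_y\bigl(\beta(y)\psi(x,y)+(1-\beta(y))\,e_y(x)\bigr).\]
This map satisfies \eqref{eq-jet}, so it is a chart near $\{0\}\times\sigma$. Let $\pi'$ be the standard bivector of this chart. It is Poisson and tangent to $\HH$. It equals $\pi$ at the points of $\sigma$, and on an open neighbourhood $O'$ of $K\cap\sigma$.

The bivectors of rank $2k$ form a smooth subbundle of $\Lambda^2T\HH$, with non-linear fibres. Let $R$ be a fibrewise retraction onto it, defined on a neighbourhood. Let $\chi$ be a cut-off function which equals $1$ near $\sigma$, and whose support is so close to $\sigma$ that $K\cap\supp\chi\subset O'$. If the support is close enough to $\sigma$, then
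\[\pi_t=R\bigl(\pi+t\chi(\pi'-\pi)\bigr)\]
is defined and is $C^0$-close to $\pi$. It is stationary near $K$, and $\pi_1=\pi'$ near $\sigma$.

It remains to adjust $h$. In the chart $\Psi$, the curvature of $h$ restricts to a closed $\R^r$-valued 2-form on each plaque $\{y=\text{const}\}$. These forms vanish near $K\cap\sigma$, and so do their radial primitives. Regard the primitives as a 1-form $\eta$ in the chart, and multiply it by a cut-off function chosen as before. Adding this form to $h$, with the appropriate sign, makes the connection flat along the plaques near $\sigma$ and does not change it near $K$. Join the two connections linearly and conclude by (H).
\end{proof}

\begin{proposition}\label{prop-skeleton}
After a homotopy of $\Pi_0$ through horizontal bivectors tangent to $\HH$, stationary over a neighbourhood of $\supp\mu$, there are a finite complex $\Sigma\subset X$ of smoothly embedded simplices and an open set $N\supset\Sigma\cup\supp\mu$ such that:
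\begin{enumerate}
\item[(1)] $\Pi_0$ is Poisson over $N$;
\item[(2)] $T\sigma\cap E=0$ for every closed simplex $\sigma$ of $\Sigma$;
\item[(3)] there is an injective bundle map $\alpha_0:E\to\R^r$ over $X\setminus\Sigma$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take the triangulation of Theorem \ref{thm-jiggle}, and let $\Sigma$ be its skeleton of dimension $\dim X-2k$. Apply Lemma \ref{lem-simplex} to the simplices of $\Sigma$ one after another. At each stage $K$ is the union of $\supp\mu$ and the simplices already treated. Condition (2) is open in the $C^0$-topology, so it can be preserved throughout. This gives (1) and (2).

The complement $X\setminus\Sigma$ deformation retracts onto the dual complex, which has dimension $2k-1$. Give $E$ a compatible complex structure. The space of complex linear injections $\C^k\to\C^{2k-1}$ is $(2k-2)$-connected. Hence $E$ embeds in the trivial bundle $\C^{2k-1}=\R^{4k-2}\subset\R^r$ over $X\setminus\Sigma$.
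\end{proof}

Since $\pi$ has not changed near $\supp\mu$, we still have $\pi^\sharp(d\mu)=0$.

\section{Proof of the main theorem, second step: away from the skeleton}

We now construct the data required by Proposition \ref{prop-rescale}: first the scale, then the conical framing. We keep the notation of Proposition \ref{prop-skeleton}.

\subsection{Step 2.1: the necks}

\begin{lemma}\label{lem-necks}
There are finitely many boxes in $N$, whose necks are disjoint from each other and from $\Sigma$, and a scale $b$ for these boxes which is positive on $\Sigma$.
\end{lemma}

\begin{proof}
Fix a non-increasing smooth function $\chi:[0,\infty)\to[0,1]$ which equals $1$ on $[0,0.6]$ and vanishes on $[0.9,\infty)$. The scale will be a sum $b=\sum b_j$, where $b_j$ is supported in the $j$-th box $D_{\epsilon_j}\times V_j$ and
\[b_j(x,y)=w_j(y)\,\chi(|x|/\epsilon_j).\]
Here $w_j\geq0$ has compact support in the interior of $V_j$.

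Any such sum is a scale, provided the necks are disjoint. Indeed, $d_\F b_j$ is supported in the interior of the $j$-th neck. On that neck the other summands are constant on the annuli $\{y=\text{const}\}$, so they depend only on $y$.

We treat the simplices of $\Sigma$ in order of increasing dimension. Suppose that the boxes chosen so far have necks disjoint from each other and from $\Sigma$, and that the sum of their functions is positive on all simplices preceding $\sigma$. This sum vanishes on a compact subset $\sigma'$ of $\sigma$, contained in the interior of $\sigma$. If $\sigma'$ is empty, there is nothing to do. Otherwise choose a transversal $\tau\supset\sigma$ and a Darboux chart $\Psi$ along it with $\Psi(0,y)=y$. We claim that, for small $\epsilon$,
\begin{equation}\label{eq-isolated}
\Psi(D_\epsilon\times\sigma')\cap\Sigma=\sigma'.
\end{equation}

If not, there are points $z_i=\Psi(x_i,y_i)\in\Sigma$ with $y_i\in\sigma'$, $x_i\neq0$ and $x_i\to0$. After passing to a subsequence, $y_i\to y\in\sigma'$ and all $z_i$ lie in one closed simplex $\sigma''$ of $\Sigma$. This simplex contains the interior point $y$ of $\sigma$, so it contains $\sigma$, and hence the $y_i$. In the chart $\Psi$, the secants from $y_i$ to $z_i$ point in the $x$-direction. A limit of their directions is therefore a nonzero vector of $T_y\sigma''\cap E_y$. This contradicts Proposition \ref{prop-skeleton}(2), and proves the claim.

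The earlier necks are compact and miss $\sigma'$. So, for small $\epsilon$, they also miss $\Psi(D_\epsilon\times\sigma')$. Fix such an $\epsilon$ for which \eqref{eq-isolated} holds. If $V$ is a small enough compact neighbourhood of $\sigma'$ in $\tau$, then the box $\Psi(D_\epsilon\times V)$ misses the earlier necks, and its own neck misses $\Sigma$. Add this box, with a function $w$ which is positive on $\sigma'$.
\end{proof}

We now put
\begin{equation}\label{eq-u}
u=\mu+(1-\mu)\,b.
\end{equation}
Since $\mu$ is constant on the leaves, $u$ is again a scale. It is positive on $\Sigma$, and $\mu=0$ wherever $u=0$.

\subsection{Step 2.2: the conical framing}

\begin{lemma}\label{lem-framing}
The scale $u$ admits a conical framing.
\end{lemma}

\begin{proof}
We start from the injective map $\alpha_0$ over $X\setminus\Sigma$, and apply Theorem \ref{thm-gromov} twice.

\emph{On the necks.} Consider one neck, and enlarge $V$ slightly to an open set $V'$. Let $S^{2k-1}\subset\R^{2k}$ be the unit sphere. For a map $g:S^{2k-1}\times V'\to\R^r$, put
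\[f_0(x,y)=|x|\,g(x/|x|,y).\]
Then $\Eu(f_0)=f_0$. The map $d_\F f_0$ is injective if and only if
\begin{equation}\label{eq-rel}
(g,\ dg|_{TS^{2k-1}}):\R\oplus TS^{2k-1}\longrightarrow\R^r\quad\text{is injective}.
\end{equation}
This is an open condition on the 1-jet of $g$. To check that it is ample, fix the value of the jet and its restriction to a hyperplane. If the hyperplane contains $TS^{2k-1}$, then \eqref{eq-rel} holds for all extensions or for none. Otherwise it holds either for none, or precisely when one remaining derivative avoids a subspace of dimension $2k-1$. This subspace has codimension $r-2k+1\geq2$.

The restriction of $\alpha_0$ to $\{|x|=3\epsilon/4\}\times V'$ gives a formal solution of \eqref{eq-rel}: take its value on the unit radial vector in place of $g$, and its restriction to $TS^{2k-1}$ in place of $dg|_{TS^{2k-1}}$. By Theorem \ref{thm-gromov}, it is homotopic to a solution $g$. Thus, near the neck, $d_\F f_0$ is homotopic to $\alpha_0$ through injective maps. The necks are disjoint compact subsets of $X\setminus\Sigma$. So, after a homotopy of $\alpha_0$, we may assume that $\alpha_0=d_\F f_0$ near their union, with $\Eu(f_0)=f_0$ there.

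\emph{On $N\setminus\Sigma$.} Injectivity of $d_\F f$ is an open condition on the 1-jet of $f$, and it is ample by the same argument. Apply Theorem \ref{thm-gromov} relative to the necks. We obtain a map $f_1:N\setminus\Sigma\to\R^r$ which equals $f_0$ near the necks, and a homotopy $\alpha_t$ of injective maps over $N\setminus\Sigma$ from $\alpha_0$ to $\alpha_1=d_\F f_1$.

Let $\beta:X\to[0,1]$ have support in $N$ and equal $1$ near $\supp u$. Over $X\setminus\Sigma$, define $\alpha'_z=(\alpha_{\beta(z)})_z$. Then $\alpha'$ is injective, and it equals $d_\F f_1$ near $\supp u\setminus\Sigma$.

\emph{Across $\Sigma$.} Let $W$ be an open neighbourhood of $\Sigma$ whose closure lies in $\{u>0\}$ and misses the necks. Let $\kappa$ be a function which vanishes near $\Sigma$ and equals $1$ outside a compact subset of $W$. Then $f=\kappa f_1$ extends smoothly to $N$. Put $\alpha=d_\F f$ on $W$, and $\alpha=\alpha'$ elsewhere. The pair $(\alpha,f)$ satisfies (i), (ii) and (iii) of Definition \ref{def-scale}.
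\end{proof}

\subsection{Step 2.3: conclusion}

\begin{proof}[End of the proof of the main theorem]
First perform the homotopy of Proposition \ref{prop-skeleton}. Take the scale $u$ of \eqref{eq-u} and the conical framing $(\alpha,f)$ of Lemma \ref{lem-framing}. The function $\mu$ is constant on the leaves and vanishes where $u=0$. Hence
\[\bigl((1-\mu)\alpha,\ (1-\mu)f\bigr)\]
is also a conical framing. Apply Proposition \ref{prop-rescale} to it. We obtain a path of invariant bivectors of rank $2k$, which starts at $h_*\pi$ and ends at a Poisson structure. Their images project into $E\subset T\HH$.

At a point where $\mu=1$ we have $u=1$ and $d_\F u=(1-\mu)\,d_\F b=0$. So $A=\id$ there, by \eqref{eq-A}, and $(1-\mu)\alpha=0$. Therefore the path is stationary over $\mu^{-1}(1)$.
\end{proof}

\begin{remark}
The bound $r\geq4k-2$ was used only for Proposition \ref{prop-skeleton}(3), while the rest of the proof needs $r\geq2k+1$. In particular, if $M$ is $(2k-1)$-connected, then $E$ is trivial over the dual complex, and part (a) holds with a torus of dimension $2k+1$. We do not know the smallest dimension that works in general.
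\end{remark}

\end{document}
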